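# Minimizing Formula Size from a Truth Table Is NP-Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Minimum Formula Size Problem (MFSP) asks whether a total Boolean function, given by its truth table, has a De Morgan formula with at most $s$ leaves. We prove that MFSP is NP-hard under randomized polynomial-time many-one reductions with one-sided error, even to approximate within a constant factor $1+\varepsilon$. The same holds for formulas over any fixed finite complete basis, for monotone formulas, and for formulas of any fixed depth at least five.

## 1. Introduction

The *size* of a formula is its number of variable leaves. Constants and negations are free. Let $L(f)$ be the minimum size of a De Morgan formula for $f$. For $d\ge2$, let $L_d(f)\le L(f)$ be the minimum size when every Boolean function of at most $d$ arguments is allowed as a gate. A *depth-$D$ formula* has at most $D$ layers of unbounded fan-in AND and OR gates above its literals.

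MFSP asks, given the truth table of $f$ and an integer $s$, whether $L(f)\le s$. It is the formula version of the Minimum Circuit Size Problem [KC00], and it lies in NP.

### Previous results

To my knowledge, the best previous worst-case hardness result for MFSP is Ilango's theorem that it is not in P under the Exponential Time Hypothesis [I21]. This is also the status reported in [CRGS26].

NP-hardness of truth-table minimization was known in other settings:

- for DNFs (Masek; see [AHMPS08]) and OR-AND-MOD circuits [HOS18];
- for formulas of each fixed depth, under randomized *quasipolynomial*-time reductions [I20];
- for multi-output circuits [ILO20] and for *partial* truth tables [H22], under randomized reductions.

Formula minimization is $\Sigma_2^p$-complete when the input is itself a formula [BU11, J26]. This does not give hardness for truth tables, which can be exponentially longer.

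### New results

**Theorem 1.** For every $d\ge2$ there are $\varepsilon>0$ and a randomized polynomial-time algorithm that maps a 3-CNF $\varphi$ to the truth table of a total Boolean function $f$ and an integer $s$ such that:

1. If $\varphi$ is satisfiable, then $f$ always has a depth-5 formula of size at most $s$. In particular, $L(f)\le s$.
2. If $\varphi$ is unsatisfiable, then $L_d(f)>(1+\varepsilon)s$ with probability at least $1-2^{-|\varphi|}$.

**Corollary 2.** Given a total truth table, each of the following is NP-hard to approximate within some constant factor greater than 1, under randomized polynomial-time many-one reductions:

- (a) De Morgan formula size;
- (b) formula size over any fixed finite complete basis with constants, including the full binary basis;
- (c) depth-$D$ formula size for any $D\ge5$, with a factor independent of $D$;
- (d) monotone formula size of a monotone function.

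In particular, MFSP $\in$ P implies NP $=$ ZPP.

Part (c) improves the reduction time in [I20] from quasipolynomial to polynomial for $D\ge5$. The constant $\varepsilon$ is very small, and nothing is claimed about general circuits.

### The idea

Our use of a tight size budget loosely echoes the work of Alrabbaa, Baader, Borgwardt, Koopmann and Kovtunova on small description-logic proofs [ABBKK20]. In their tiling reduction, a tight size budget allows each grid cell to be represented only once, so a small proof defines a consistent labelling of the grid. They also study tree-shaped proofs, which must re-derive a lemma wherever it is used. Both features have analogues in our reduction.

Give each vertex $v$ of a graph a random table $T_v$, and take two further random functions $Z_1,Z_2$ as expensive "lemmas". On an edge $(u,v)$, our function is

$$(T_u(x)\wedge Z_1(y))\vee(T_v(x')\wedge Z_2(y)).$$

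Given a proper $k$-colouring, a formula can store each table once and compute $Z_1,Z_2$ once per colour. Conversely, a formula of about that size can be cut into $O(k)$ pieces, each with too few $y$-leaves to predict $Z_1,Z_2$. The tight budget lets us assign table entries to pieces, and adjacent entries can rarely share a piece. This gives an almost proper colouring.

In [ABBKK20] the calculus is fixed, so "represented once" is a syntactic property. A formula may encode its tables arbitrarily, and our main task is to replace that property by an entropy argument. For this we adapt the conditioning method known as pinning or correlation rounding [M08, BRS11, RT12]. Random tables also appear in the reductions of [ILO20, H22]. Counting the leaves of one block of variables goes back to Nechiporuk [N66].

## 2. Tools

Fix $d\ge 2$. Unless stated otherwise, formulas have arbitrary gates of fan-in at most $d$. Logarithms are binary, and $[\,\cdot\,]$ denotes the truth value of a condition.

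### 2.1 Counting and synthesis

**Lemma 3** (Riordan–Shannon counting). There is an integer $c_d$ such that, with $\lambda=\lceil\log(n+1)\rceil+c_d$, at most $2^{(\ell+1)\lambda}$ functions of $n+1$ given variables have formulas of size at most $\ell$.

*Proof.* Absorb constants and unary gates into neighbouring gates. What remains is a constant, a literal, or a tree with at most $\ell$ leaves whose gates have fan-in at least two. In prefix notation it is described by $O(\ell+1)$ symbols from an alphabet depending only on $d$, together with at most $\ell$ variable names. ∎

**Lemma 4** (Lupanov [L61]). Every function of $m$ variables has an OR-AND-OR formula of size at most $(1+o(1))2^m/\log m$.

The leading constant 1 is essential here, so the appendix includes a proof.

### 2.2 A hard colouring problem

We use two published theorems.

- **[FHKS02]** For some $\gamma>0$, it is NP-hard to distinguish 3-colourable 5-regular graphs from 5-regular graphs in which every 3-colouring leaves at least a $\gamma$ fraction of the edges monochromatic.
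- **[R98]** If a two-prover one-round game has value at most $1-\gamma'$, with $\gamma'>0$, then its $w$-fold parallel repetition has value at most $2^{-cw}$. Here $c>0$ depends only on $\gamma'$ and the sizes of the answer sets.

The next lemma is a standard consequence, in the style of [FGLSS96, FK98].

**Lemma 5.** For every $C$ there are integers $k,\Delta$ such that the following is NP-hard. Given an $N$-vertex graph $G$ with all degrees between 1 and $\Delta$, distinguish:

- **Yes:** $G$ is $k$-colourable.
- **No:** every independent set of $G$ has at most $N/(Ck)$ vertices.

*Proof.* Let $\Gamma$ be an instance from [FHKS02]. Choose a random edge and a random endpoint of it. One prover returns one of the six proper colourings of the edge, and the other returns a colour for the endpoint. They win if they agree. On a no-instance, this game has value at most $1-\gamma/2$. Choose a constant $w\ge1$ so that its $w$-fold repetition then has value at most $1/C$, and put $k=6^w$.

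The vertices of $G$ are the pairs $(\bar e,\bar a)$, where $\bar e\in E(\Gamma)^w$ and $a_j$ is a proper colouring of $e_j$. Join $(\bar e,\bar a)$ and $(\bar e',\bar a')$ if there is a tuple $\bar p$ with $p_j\in e_j\cap e'_j$ for all $j$ and $a_j(p_j)\ne a'_j(p_j)$ for some $j$. The $k$ vertices with the same $\bar e$ form a clique, and all degrees are at most $\Delta=60^w$.

Suppose $\psi$ is a proper 3-colouring of $\Gamma$. For each $\bar\pi\in S_3^w$, the vertices with $a_j=\pi_j\circ\psi|_{e_j}$ for all $j$ form an independent set. These $k$ sets partition $G$.

Conversely, an independent set $I$ gives at most one answer to each $\bar e$, and its answers agree on every shared tuple $\bar p$. It therefore defines strategies that win whenever $\bar e$ occurs in $I$. This has probability $|I|/(N/k)$, which on a no-instance is at most $1/C$. ∎

Taking disjoint copies of $G$ preserves both cases. We may thus assume that $N$ exceeds $|\varphi|$ and any required constant.

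### 2.3 Cutting a formula

Let $U$ be the set of the four maps $\{0,1\}\to\{0,1\}$. Call $D:U^r\to\{0,1\}$ a *combiner* if it has the following property.

> For every $i$ and every fixing of the arguments $\mu_j$ with $j\ne i$, there are a bit $h$ and a map $\omega\in U$ such that $D(\mu_1,\dots,\mu_r)=\omega(\mu_i(h))$ for all $\mu_i\in U$.

**Lemma 6.** Let $F(z)$ be a formula of size $\ell$. Mark some variables, and suppose that at most $\Lambda B$ leaves carry marked variables, where $B\ge1$. For every integer $r\ge2d\Lambda+1$ we can write

$$F(z)=D(P_1(z),\dots,P_r(z)),$$

where $D$ is a combiner and each *piece* $P_i$ maps inputs to $U$. The function $(z,h)\mapsto P_i(z)(h)$ has a formula of size at most $\ell_i+1$ with at most $B$ marked leaves, where the $\ell_i$ are nonnegative integers with sum $\ell$.

*Proof.* Process the tree from the leaves upward. Select a gate if more than $B$ marked leaves lie below it and below no previously selected gate. At most $\Lambda$ gates are selected. After they are deleted, every connected component has at most $B$ marked leaves.

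Now also select all lowest common ancestors of pairs of selected gates. The resulting set has at most $2\Lambda$ gates and is closed under lowest common ancestors. Deleting it leaves at most $2d\Lambda+1$ components. Each component receives an input from at most one selected gate, because the lowest common ancestor of two such gates would lie in the component.

Replace that input, if present, by a new variable $h$. The $i$th component then defines $P_i(z)(h)$. Let $\ell_i$ count its original variable leaves. Pad to $r$ pieces with unused constant pieces.

Define $D$ by evaluating the tree with the $i$th component replaced by $\mu_i$, using the argument 0 if the component has no input from a selected gate. The bit entering component $i$ does not depend on $\mu_i$, and the rest of the tree sees only the bit leaving it. So $D$ is a combiner. ∎

### 2.4 Entropy

Write $\mathrm H$ for entropy and $\mathrm I$ for mutual information. The *total correlation*

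$$\mathrm{TC}(X_1,\dots,X_r)=\sum_i\mathrm H(X_i)-\mathrm H(X_1,\dots,X_r)\ \ge 0$$

is the relative entropy of the joint law with respect to the product of its marginals. By Pinsker's inequality, these two laws have total variation distance at most $\sqrt{\mathrm{TC}}$. Conditional total correlation is defined using conditional entropies.

## 3. The reduction

### Constants

Take $k,\Delta$ from Lemma 5 with $C=8000d$. Set

$$r=4000dk,\qquad \tau=\frac1{16r},\qquad p=\Big(\frac{\tau^2}{2}\Big)^r,\qquad \zeta=\Big(\frac p{24}\Big)^2 .$$

In the No case, independent sets thus have at most $N/(2r)$ vertices. Choose a rational $0<\theta\le1/(3k)$ with

$$(7k+16r\Delta)\sqrt\theta\le\frac{\zeta}{2\Delta},\tag{1}$$

and put $\varepsilon=\theta/4$. These constants depend only on $d$. From now on $N$ is sufficiently large in terms of them.

### Construction

Let $G=(V,E)$ be an instance of Lemma 5. An *arc* is an ordered pair of adjacent vertices. There are between $N$ and $\Delta N$ arcs. Compute a proper colouring $\kappa:V\to\{1,\dots,\Delta+1\}$ greedily. Put

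$$m=3\lceil\log N\rceil,\qquad M=2^m,\qquad S=NM.$$

Let $W=2^{m'}$ be the power of two with $\theta S/2<W\le\theta S$. Then $m\le m'\le2m$.

Choose independent, uniformly random functions

$$T_v:\{0,1\}^m\to\{0,1\}\quad(v\in V),\qquad Z=(Z_1,Z_2):\{0,1\}^{m'}\to\{0,1\}^2 .$$

The collection $T=(T_v)_v$ consists of $S$ bits.

An input of $f=f_{T,Z}$ consists of two vertex names $u,v$ of $\lceil\log N\rceil$ bits each, blocks $x_1,\dots,x_{\Delta+1}\in\{0,1\}^m$, and $y\in\{0,1\}^{m'}$. If $(u,v)$ is not an arc, the value is 0. Otherwise it is

$$\big(T_u(x_{\kappa(u)})\wedge Z_1(y)\big)\vee\big(T_v(x_{\kappa(v)})\wedge Z_2(y)\big).\tag{2}$$

The number of variables is $n=\Theta(m)=O(\log N)$, so the truth table can be written in polynomial time. Let $\lambda=\log m+O(1)$ be as in Lemma 3. The reduction outputs $f$ and

$$s=\lfloor (S+3kW)/\lambda\rfloor .$$

### The Yes case

Let $\chi$ be a proper $k$-colouring. Let $A_j(u,v)$ say that $(u,v)$ is an arc with an endpoint of colour $j$. Then

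$$f=\bigvee_{j=1}^k\Big(A_j\wedge\big([\chi(u)\ne j]\vee Z_1(y)\big)\wedge\big([\chi(v)\ne j]\vee Z_2(y)\big)\wedge\bigwedge_{w:\chi(w)=j}\big([w\notin\{u,v\}]\vee T_w(x_{\kappa(w)})\big)\Big).$$

Indeed, on an arc the terms $j=\chi(u)$ and $j=\chi(v)$ are the two terms of (2), and all other terms vanish.

Write each of the $N+3k$ conditions on $(u,v)$ as a DNF of size $O(N^2\log N)$. Apply Lemma 4 to each $T_w$ and to each occurrence of $Z_1,Z_2$. After merging adjacent OR gates, the formula has depth five. Its size is at most

$$(1+o(1))\frac{S+2kW}{\log m}+O(N^3\log N)=(1+o(1))\frac{S+2kW}{\lambda}\le s,$$

since $S\ge N^4$ and $W>\theta S/2$. This proves part 1 of Theorem 1.

## 4. The No case

Put $B=W/(256\lambda)$. Call $Z$ *unpredictable* if

$$\Pr_y\big[Z(y)\in\{00,\ g_0(y),\ g_1(y)\}\big]<\tfrac78$$

for all $g_0,g_1:\{0,1\}^{m'}\to\{0,1\}^2$ whose four coordinate functions each have a formula of size at most $2B$.

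**Lemma 7.** A random $Z$ is unpredictable with probability $1-2^{-\Omega(W)}$.

*Proof.* For fixed $g_0,g_1$, the $W$ events indexed by $y$ are independent, and each has probability at most $3/4$. By Hoeffding's inequality, the probability that at least $7W/8$ occur is at most $e^{-W/32}$. By Lemma 3, there are at most $2^{4(2B+1)\lambda}=2^{W/32+4\lambda}$ pairs $g_0,g_1$. Take a union bound. ∎

**Proposition 8.** Let $G$ be a No instance and let $Z$ be unpredictable. Then at most $2^{S-W+1}$ of the $2^S$ collections $T$ satisfy

$$L_d(f_{T,Z})\le(S+4kW)/\lambda.\tag{3}$$

Since $3kW\le S$ and $kW>\theta S/2$, the right side of (3) is at least $(1+\varepsilon)s$. Also $W=\Omega(N^4)$ and $N\ge|\varphi|$. So Lemma 7 and Proposition 8 imply part 2 of Theorem 1.

To prove the proposition, fix $G$ and $Z$, and suppose that more than $2^{S-W+1}$ collections satisfy (3). Fix a witnessing formula $F_T$ for each of them.

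We use two kinds of inputs.

- A *probe* is a tuple $q=(u,v,x,x',y)$, where $(u,v)$ is an arc and $x,x'\in\{0,1\}^m$. Its input $z(q)$ has names $u,v$, has $x$ in block $\kappa(u)$ and $x'$ in block $\kappa(v)$, has zeros in the other blocks, and ends with $y$. This is well defined because $\kappa(u)\ne\kappa(v)$.
- There is a point $y^*$ with $Z(y^*)=10$, since otherwise the constants $g_0=01$ and $g_1=11$ would contradict unpredictability. Fix a neighbour $u'$ of each vertex $u$, and put $z(u,x)=z(u,u',x,0^m,y^*)$.

By (2),

$$f_{T,Z}(z(u,x))=T_u(x).\tag{4}$$

### Step 1. The budget makes the pieces nearly independent

Substituting $y=y^*$ in $F_T$ removes all its $y$-leaves. By (4), the resulting function still determines $T$. By Lemma 3, at most $2^{S-W}$ of the formulas $F_T$ therefore have at most $(S-W)/\lambda-1$ leaves outside $y$. Discard them.

More than $2^{S-W}$ formulas remain. In each, the number of $y$-leaves is at most

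$$5kW/\lambda+1\le6kW/\lambda=1536\,kB.$$

Apply Lemma 6 to each one, marking the $y$-variables. This is allowed because $r\ge2d\cdot1536k+1$.

The data $(D,\ell_1,\dots,\ell_r)$ take at most $2^{4^r}(S+1)^r\le2^W$ values. So they are constant on some set $\Omega$ of at least $2^{S-2W}$ collections. Fix this $D$.

Let $T$ be uniform on $\Omega$. The pieces $P_1,\dots,P_r$ are now function-valued random variables determined by $T$. Together they determine $f_{T,Z}$, and hence $T$. Thus

$$\mathrm H(P_1,\dots,P_r)=\mathrm H(T)\ge S-2W.\tag{5}$$

On the other hand, Lemma 3 gives

$$\sum_i\mathrm H(P_i)\le\sum_i(\ell_i+2)\lambda\le S+4kW+2r\lambda\le S+(4k+1)W.$$

Therefore

$$\mathrm{TC}(P_1,\dots,P_r)\le(4k+3)W\le7k\theta S.\tag{6}$$

### Step 2. Near-independence on a typical probe

Define

$$a_i(u,x)=P_i(z(u,x))\in U,\qquad a(u,x)=(a_1(u,x),\dots,a_r(u,x)).$$

By (4), $D(a(u,x))=T_u(x)$. For a probe $q=(u,v,x,x',y)$, define

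$$X_i(q)=\big(a_i(u,x),\ a_i(v,x'),\ P_i(z(q))\big)\in U^3,\qquad X(q)=(X_1(q),\dots,X_r(q)).$$

For fixed $q$, the value $X_i(q)$ is a function of $P_i$, and $X(q)$ consists of $6r$ bits.

Given a distribution of $T$ on $\Omega$, define the *defect*

$$\begin{aligned}\delta(u,v,x,x')={}&\mathbb E_y\,\mathrm{TC}\big(X_1(q),\dots,X_r(q)\big)+\mathrm I\big(a(u,x);a(v,x')\big)\\&+\big(1-\mathrm H(T_u(x))\big)+\big(1-\mathrm H(T_v(x'))\big).\end{aligned}$$

All four summands are nonnegative. A *random probe* has a uniform arc $(u,v)$ and independent uniform $x,x',y$.

**Lemma 9.** There is a distribution $\mathcal D$ on $\Omega$ under which the average defect of a random probe is at most $\zeta/\Delta$.

*Proof.* Start with $T$ uniform on $\Omega$. Let $q_1,q_2,\dots$ be random probes, independent of each other and of $T$. Put

$$\Pi_t=(q_j,X(q_j))_{j\le t},\qquad t_0=\lceil\sqrt\theta\,S\rceil.$$

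We bound each summand of the defect conditioned on $\Pi_t$, on average over $0\le t<t_0$.

*Total correlation.* Since $X_i(q)$ is a function of $P_i$, and conditioning cannot increase entropy,

$$\mathrm H(P_i\mid\Pi_{t+1})\le\mathbb E_q\mathrm H(P_i\mid\Pi_t,X_i(q))=\mathrm H(P_i\mid\Pi_t)-\mathbb E_q\mathrm H(X_i(q)\mid\Pi_t).$$

For the whole tuple $P=(P_1,\dots,P_r)$ we have the equality

$$\mathrm H(P\mid\Pi_{t+1})=\mathrm H(P\mid\Pi_t)-\mathbb E_q\mathrm H(X(q)\mid\Pi_t).$$

Hence $\Phi_t=\mathrm{TC}(P_1,\dots,P_r\mid\Pi_t)\ge0$ satisfies

$$\mathbb E_q\,\mathrm{TC}(X_1(q),\dots,X_r(q)\mid\Pi_t)\le\Phi_t-\Phi_{t+1}.$$

By (6), the average of the left side over $t$ is at most $\Phi_0/t_0\le7k\sqrt\theta$.

*Mutual information.* Let $\xi$ be uniform in $\{0,1\}^m$, and put

$$\Psi_t=\sum_{w\in V}\mathbb E_\xi\,\mathrm H(a(w,\xi)\mid\Pi_t).$$

Then $0\le\Psi_t\le2rN$, and

$$\Psi_t-\Psi_{t+1}=\mathbb E_q\sum_{w}\mathbb E_\xi\,\mathrm I\big(a(w,\xi);X(q)\mid\Pi_t\big)\ge\mathbb E_{q,\xi}\,\mathrm I\big(a(u,\xi);a(v,x')\mid\Pi_t\big).$$

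The inequality keeps only the term $w=u$ and only the part $a(v,x')$ of $X(q)$. The tuples $(u,v,\xi,x')$ and $(u,v,x,x')$ have the same law. So the mutual-information summand has average at most $2rN/t_0\le2r/(\sqrt\theta M)=o(1)$.

*Bias.* By subadditivity and (5), for $t<t_0$,

$$\sum_{u,x}\big(1-\mathrm H(T_u(x)\mid\Pi_t)\big)\le S-\mathrm H(T\mid\Pi_t)\le2W+6rt\le8r\sqrt\theta\,S.$$

A random probe takes any given value of $(u,x)$ with probability at most $\Delta/S$, and likewise for $(v,x')$. The last two summands together therefore have average at most $16r\Delta\sqrt\theta$.

By (1), the total is at most $\zeta/(2\Delta)+o(1)\le\zeta/\Delta$. Some $t$ and some value of $\Pi_t$ achieve this bound. Let $\mathcal D$ be the law of $T$ conditioned on that value. ∎

From now on, $T$ has distribution $\mathcal D$.

### Step 3. Two adjacent entries with the same owner

Call $\alpha\in U^r$ *likely* for $(u,x)$ if $\Pr[a_j(u,x)=\alpha_j]\ge\tau$ for every $j$. The likely tuples form a product set.

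Say that piece $i$ *owns* $(u,x)$ if there are likely tuples $\alpha^0,\alpha^1$ that differ only in coordinate $i$ and satisfy $D(\alpha^0)=0$ and $D(\alpha^1)=1$.

**Lemma 10.** If $\mathrm H(T_u(x))\ge0.9$, then $(u,x)$ has an owner.

*Proof.* The binary entropy of $1/4$ is below $0.9$, so each value of $T_u(x)=D(a(u,x))$ has probability greater than $1/4$. The tuple $a(u,x)$ fails to be likely with probability at most $4r\tau=1/4$. Thus $D$ takes both values on likely tuples. Move from one such tuple to the other, one coordinate at a time. Every intermediate tuple is likely, and some step changes $D$. ∎

**Lemma 11.** There are an arc $(u,v)$, addresses $x,x'$ and an index $i$ such that $\delta(u,v,x,x')\le\zeta$ and piece $i$ owns both $(u,x)$ and $(v,x')$.

*Proof.* Let $o(u,x)$ be the least owner of $(u,x)$, or 1 if there is none.

Every $r$-colouring of $G$ has at least $N/2$ monochromatic edges. Indeed, deleting one endpoint of each such edge leaves a union of $r$ independent sets, and hence at most $N/2$ vertices. So at least a $1/\Delta$ fraction of the arcs are monochromatic.

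Apply this to the colouring $w\mapsto o(w,\xi_w)$, where the addresses $\xi_w$ are independent and uniform. Taking expectations shows that a random probe satisfies $o(u,x)=o(v,x')$ with probability at least $1/\Delta$.

By Lemma 9, the average defect conditioned on this event is at most $\zeta$. Choose a tuple in the event with defect at most $\zeta$. Since $\zeta<0.1$, both entries have owners by Lemma 10. Their least owners coincide. ∎

### Step 4. A common owner predicts $Z$

Fix $u,v,x,x',i$ from Lemma 11. Let $\alpha^0,\alpha^1$ witness that $i$ owns $(u,x)$, and let $\beta^0,\beta^1$ witness that $i$ owns $(v,x')$. Write $q_y=(u,v,x,x',y)$.

For any tuple of pieces $Q=(Q_1,\dots,Q_r)$, put $F_Q(z)=D(Q_1(z),\dots,Q_r(z))$. Let $\mathrm{err}(Q)$ be the fraction of $y$ for which the following identity fails:

$$F_Q(z(q_y))=\big(F_Q(z(u,x))\wedge Z_1(y)\big)\vee\big(F_Q(z(v,x'))\wedge Z_2(y)\big).\tag{7}$$

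By (2) and (4), the identity always holds when all the pieces come from a single $T\in\Omega$.

**Sampling the pieces independently.** Draw $Q_1,\dots,Q_r$ independently, giving $Q_j$ the law of $P_j$ under $\mathcal D$. For fixed $y$, whether (7) holds depends only on the values of the pieces at the three inputs shown. The law of these values is the product of the marginals of $X_1(q_y),\dots,X_r(q_y)$. By the inequalities of Pinsker and Jensen,

$$\mathbb E\,\mathrm{err}(Q)\le\mathbb E_y\sqrt{\mathrm{TC}(X_1(q_y),\dots,X_r(q_y))}\le\sqrt\zeta.\tag{8}$$

**Prescribing the two table entries.** For $bc\in\{00,10,01\}$, let $\mathcal E_{bc}$ be the event that

$$Q_j(z(u,x))=\alpha^b_j\quad\text{and}\quad Q_j(z(v,x'))=\beta^c_j\qquad\text{for all }j.$$

We have $\mathrm I(a(u,x);a(v,x'))\le\zeta$, and the tuples $\alpha^b,\beta^c$ are likely. By Pinsker's inequality, the condition for each single $j$ has probability at least $\tau^2-\sqrt\zeta\ge\tau^2/2$. Since the $Q_j$ are independent, $\Pr[\mathcal E_{bc}]\ge p$. Now (8) gives

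$$\mathbb E[\mathrm{err}(Q)\mid\mathcal E_{bc}]\le\sqrt\zeta/p=1/24.$$

Conditioned on $\mathcal E_{bc}$, the pieces remain independent. For $j\ne i$, the conditional law of $Q_j$ does not depend on $bc$, because $\alpha^0_j=\alpha^1_j$ and $\beta^0_j=\beta^1_j$. We can therefore couple the three conditional laws so that they use the same pieces outside position $i$.

By averaging, there are tuples $Q^{00},Q^{10},Q^{01}$ that agree outside position $i$, satisfy their respective events, and have errors summing to at most $1/8$. On $\mathcal E_{bc}$ we have $F_Q(z(u,x))=b$ and $F_Q(z(v,x'))=c$. So for at least $7/8$ of all $y$,

$$F_{Q^{00}}(z(q_y))=0,\qquad F_{Q^{10}}(z(q_y))=Z_1(y),\qquad F_{Q^{01}}(z(q_y))=Z_2(y).\tag{9}$$

**The predictor.** For $h\in\{0,1\}$, put

$$\phi^{bc}_h(y)=Q^{bc}_i(z(q_y))(h).$$

This function is obtained from a piece by fixing every variable outside $y$. It therefore has a formula of size at most $B$. Define

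$$g_h(y)=\big(\phi^{10}_h(y)\oplus\phi^{00}_h(y),\ \ \phi^{01}_h(y)\oplus\phi^{00}_h(y)\big).$$

Since XOR is an allowed gate, each coordinate has a formula of size at most $2B$.

Take any $y$ that satisfies (9) and has $Z(y)\ne00$. The three tuples agree outside position $i$, and $D$ is a combiner. So there are a bit $h$ and a map $\omega\in U$, both depending on $y$, such that

$$\omega(\phi^{00}_h(y))=0,\qquad\omega(\phi^{10}_h(y))=Z_1(y),\qquad\omega(\phi^{01}_h(y))=Z_2(y).$$

Since $Z(y)\ne00$, the map $\omega$ is not constant. It is the identity or negation, and in either case $Z(y)=g_h(y)$.

Thus $Z(y)\in\{00,g_0(y),g_1(y)\}$ for at least $7/8$ of all $y$, contradicting unpredictability. This proves Proposition 8 and completes the proof of Theorem 1. ∎

## 5. Proof of Corollary 2

Theorem 1 applies to every size measure that lies between $L_d$ and depth-5 size. Taking $d=2$ gives (a) and (c).

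For (b), let $d$ be the largest fan-in in the basis. A complete basis contains a non-monotone gate and a non-affine gate. Substituting constants into the first gives negation. Substituting constants into the second gives a non-affine function of two variables, which is AND up to negating its inputs and output. So a De Morgan formula translates into the basis with no additional variable leaves, and the measure lies between $L_d$ and $L$.

For (d), define a monotone function $g(z,z')$ on $2n$ variables:

- $g=1$ if $z_j=z'_j=1$ for some $j$;
- otherwise, $g=0$ if $z_j=z'_j=0$ for some $j$;
- otherwise, $g=f(z)$.

Take a De Morgan formula for $f$ with negations only at the leaves, and replace each $\neg z_j$ by $z'_j$ to obtain $F'$. Then

$$g=\Big(F'\wedge\bigwedge_j(z_j\vee z'_j)\Big)\vee\bigvee_j(z_j\wedge z'_j).$$

Conversely, substituting $z'_j=\neg z_j$ in $g$ gives $f$. The monotone formula size of $g$ thus lies between $L(f)$ and $L(f)+4n$. Since $n=o(s)$, a constant gap remains.

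Finally, the reduction never errs on satisfiable formulas. So MFSP $\in$ P gives NP $\subseteq$ coRP. Then NP $=$ coNP $\subseteq$ RP, and hence NP $=$ ZPP. ∎

## Appendix: proof of Lemma 4

This is Lupanov's sphere method. Let $g$ be a function of $m$ variables, and let $t$ be the power of two with $m/4<t\le m/2$. Split the variables into blocks $x,a,b,w$ with

$$|x|=t,\qquad |a|=\lceil3\log m\rceil,\qquad |b|=\lceil2\log\log m\rceil.$$

Take a linear map $\mathbb F_2^t\to\mathbb F_2^{\log t}$ that sends the unit vectors $e_1,\dots,e_t$ to all $t$ vectors of the target. As $c$ ranges over its kernel, the *spheres* $\{c\oplus e_i:1\le i\le t\}$ partition $\{0,1\}^t$. Membership in a sphere has a CNF of size $O(t^2)$.

Partition the values of $b$ into $(1+o(1))2^{|b|}/\log m$ groups, each of size at most $\sigma=\lfloor\log m-2\log\log m\rfloor$.

For each value $w_0$, sphere $K$ with centre $c$, group $R$, and subset $R'\subseteq R$, form the CNF

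$$[w=w_0]\wedge[x\in K]\wedge[b\in R']\wedge\bigwedge_{a_0}\Big([a\ne a_0]\vee\bigvee_{i\in I(a_0,R')}[x_i\ne c_i]\Big),$$

where

$$I(a_0,R')=\big\{i:\{b_0\in R:g(c\oplus e_i,a_0,b_0,w_0)=1\}=R'\big\}.$$

The OR of these CNFs computes $g$.

Fix $(w_0,K,R)$. For each $a_0$, the sets $I(a_0,R')$ partition $\{1,\dots,t\}$ as $R'$ varies. The CNFs for this triple therefore have total size at most

$$t\,2^{|a|}+2^\sigma\big(O(m^2)+|a|2^{|a|}\big)=(1+o(1))\,t\,2^{|a|}.$$

There are $(1+o(1))\,2^{|w|}(2^t/t)\,2^{|b|}/\log m$ triples. Multiplying gives the bound. ∎
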